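\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\se}{\mathsf{e}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Map}{\operatorname{Map}}
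\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\rk}{\operatorname{rk}}

\title[A Petri theorem linear in the gonality]{A Petri theorem linear in the gonality, and stability for maps of degree below the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be any smooth projective curve of genus $g$ and gonality $\gamma$, in any characteristic. We prove that the line bundles whose Petri map kills a nonzero tensor of rank at most $k$ have codimension at least $\epsilon_k\gamma$ in the Picard variety, for an explicit $\epsilon_k>0$. The linear dependence on $\gamma$ is optimal. It follows that $W^r_d(C)$ is irreducible of the expected dimension whenever $g-d$ is at most a constant times $\gamma$, with the constant depending only on $r$. Over $\C$ we deduce that, once these line bundles are discarded, Segal's theorem on maps $C\to\P^r$ holds integrally in a range linear in $\gamma$, starting in degrees below the genus. We also compute the top virtual Hodge numbers of the corresponding open substack of $\M_{g,n}(\P^r,d)$ for $d\geq(1-\epsilon)g$.
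\end{abstract}

\maketitle

\section{Introduction}

Let $\M_{g,n}(\P^r,d)$ be the moduli stack of degree-$d$ maps from smooth $n$-pointed curves of genus $g$ to $\P^r$, and let $\Mor_d(C,\P^r)$ be the space of maps from a fixed curve $C$. Both spaces stabilize as $d$ grows. Segal \cite{Segal} showed that $\Mor_d(C,\P^r)$ has the homology of the space $\Map_d(C,\P^r)$ of continuous maps up to dimension $(d-2g)(2r-1)$. Kannan and Song \cite{KS} showed that the virtual Hodge numbers of $\M_{g,n}(\P^r,d)$ stabilize in high weight; their range lies above twice the expected dimension unless $d>2g$.

The two results stop at $2g$ for the same reason, which is the presence of special line bundles. In \cite{KS} these produce a correction term $f_{g,r}$, computed there for $g\leq2$. The theorems of Griffiths--Harris \cite{GH} and Gieseker \cite{Gieseker} control special line bundles on a general curve. Our goal is to control them on every curve, in a range whose length has the best possible order (Theorem \ref{thm:petri}), and then to carry both stability results below the genus (Theorem \ref{thm:segal} and Corollary \ref{cor:hodge}).

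Let $C$ be a smooth connected projective curve of genus $g\geq2$ and gonality $\gamma$ over an algebraically closed field. We write line bundles additively and denote the canonical bundle by $K$. A \emph{Petri relation} on a line bundle $L$ is a nonzero element of the kernel of
\[ \mu_L\colon H^0(L)\otimes H^0(K-L)\to H^0(K). \]
Its \emph{rank} is its rank as a tensor. Let
\[ \Sigma^k_d\subset\Pic^d(C) \]
be the closed set of line bundles carrying a Petri relation of rank at most $k$. The scheme $G^r_d(C)$ of linear series is smooth of the expected dimension
\[ \rho=g-(r+1)(g-d+r) \]
at every point lying over the complement of $\Sigma^{r+1}_d$. Set $\lambda_k:=28^k\,k!$.

\begin{mainthm}\label{thm:petri}
For every curve $C$, in every characteristic, and for all $k\geq1$ and $d\in\Z$,
\[ \codim\bigl(\Sigma^k_d,\Pic^d(C)\bigr)\geq\frac{\gamma}{\lambda_k}. \]
\end{mainthm}

In the other direction, $\Sigma^2_{g-\gamma+1}$ has codimension at most $2\gamma-1$ whenever $2\gamma-1\leq g$; see \S\ref{subsec:examples}. So for fixed $k\geq 2$, the gonality of such a curve determines up to a constant factor the codimension in which Petri's condition first fails. The Brill--Noether theorem follows in the same range.

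\begin{maincor}\label{cor:BN}
Let $r\geq1$ and $g-d+r\geq1$. If
\[ (r+1)(g-d+r)+2\leq\frac{\gamma}{\lambda_{r+1}}, \]
then $W^r_d(C)$ is irreducible, normal and Cohen--Macaulay of dimension $\rho$.
\end{maincor}

For the remaining results we work over $\C$ and fix $r\geq1$. Let
\[ \Mor^\circ_d(C,\P^r)\subset\Mor_d(C,\P^r) \]
be the open set of nondegenerate maps $f$ with $f^*\calO(1)\notin\Sigma^{2r+2}_d$. It is smooth, and it contains every nondegenerate map if $d>2g-2$ or if $C$ is general. Set $\beta_r:=40(r+1)^2\lambda_{2r+2}$.

\begin{mainthm}\label{thm:segal}
Let $m\geq1$ be an integer and let $C$ be any curve of gonality $\gamma\geq\beta_rm$. For all $d\geq g-m$, the inclusion
\[ \Mor^\circ_d(C,\P^r)\to\Map_d(C,\P^r) \]
induces an isomorphism on $H_i(-;\Z)$ for $i\leq m$.
\end{mainthm}

We now let the curve vary, using the notation of \cite{KS}. Thus $\se^{\bbS_n}$ is the $\bbS_n$-equivariant Serre characteristic and $\bbL$ is the class of the affine line. The subscript $\ve^n$ means that the $n$ markings may collide. The operators $h_k^\perp$ and $e_k^\perp$ extract the multiplicities of the trivial and sign representations of $\bbS_k$. Put
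\[ \mathsf P_n:=\se^{\bbS_n}(\Pic^d_{g,\ve^n}). \]
By \cite[\S4]{KS}, this class is independent of $d$ and equals $h_{2g-1}^\perp\se^{\bbS_{n+2g-1}}(\M_{g,\ve^{n+2g-1}})/\se(\P^{g-1})$. The spaces $\Mor^\circ_d(C,\P^r)$ are the fibers of an open substack $\M^\circ_{g,\ve^n}(\P^r,d)\subset\M_{g,\ve^n}(\P^r,d)$ of dimension
\[ \Delta=3g-3+n+(r+1)d-r(g-1). \]

\begin{maincor}\label{cor:hodge}
Let $m\geq1$, $g\geq4\beta_rm$ and $d\geq g-m$. In all weights at least $2\Delta-m$,
\[ \se^{\bbS_n}\bigl(\M^\circ_{g,\ve^n}(\P^r,d)\bigr)=\sum_{k\geq0}(-1)^k\,e_k^\perp\mathsf P_{n+k}\cdot\frac{\bbL^{(r+1)(d-k-g+1)}}{\bbL-1}, \]
where the right side is expanded in descending powers of $\bbL$.
\end{maincor}

No Brill--Noether correction appears in this formula, and replacing $d$ by $d+1$ multiplies it by $\bbL^{r+1}$. The virtual Hodge numbers of $\M^\circ$ are therefore stable in a range of weights linear in $g$, from degree $(1-\epsilon)g$ onward, where $\epsilon>0$ depends only on $r$.

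\subsection{Examples and sharpness}\label{subsec:examples}
A linear bound matters most for curves whose gonality is proportional to their genus. For example, every complex modular curve attached to a congruence subgroup has $\gamma\geq\frac{21}{200}(g-1)$ \cite{Abramovich}. For each $r$ there is thus an $\epsilon>0$ such that all modular curves of large genus satisfy the Brill--Noether theorem for $g^r_d$'s with $d\geq(1-\epsilon)g$.

To see that a linear bound is the most one can ask for, suppose $2\gamma-1\leq g$ and let $P$ be a pencil of degree $\gamma$. Then $h^0(K-2P)\geq g-2\gamma+2$. For any effective $D$ of degree $g-2\gamma+1$, both $P+D$ and its residual contain $P$, which gives a Petri relation of rank two. These bundles form a subset of $\Sigma^2_{g-\gamma+1}$ of codimension $2\gamma-1$. They also make the dimension of $W^1_{g-\gamma+1}(C)$ larger than expected.

Some line bundles must be discarded before the space of maps has the expected dimension, even when $\gamma$ is proportional to $g$. Let $C$ be a double cover of a general curve $C'$ of genus $\lfloor g/10\rfloor$, so that $\gamma\geq g/20$. For even $d$ near $g$, the nondegenerate maps factoring through $C'$ form a family of dimension about $(\frac12+\frac{2r}5)g$. For $r\geq2$ this exceeds the expected dimension, which is about $g$.

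Our results do not describe such components, so they do not compute all of $f_{g,r}$. The constants $\lambda_k$ are not optimized, and we do not know whether they can be taken independent of $k$.

\subsection{Basepoints and Petri relations}
Here is the idea behind Theorem \ref{thm:petri}. Suppose a relation $\sum_{i=1}^kv_iw_i=0$ exists along a subvariety of codimension $c$, and that relations of smaller rank are much rarer. Positivity of the Picard bundle lets us force $v_1,\dots,v_{k-1}$ to vanish on any reduced divisor $X$ of degree $j=28c$. Put $M=L-X$. A dimension count shows that $X$ can still move almost freely when $M$ is held fixed, and that $h^0(K-M)$ is close to $j$. We then show that $v_k$ vanishes on most of $X$, so that all the $v_i$ can be held fixed too.

The relations $(w_1,\dots,w_k)$ now form a vector space of dimension at most about $j$, and it has members vanishing at almost $j$ general points. So at some stage a general point imposes only one condition on a space of at least two independent relations. This forces $K-M$ to be a sum of two moving line bundles, and such sums have codimension proportional to $\gamma$.

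For Theorem \ref{thm:segal} we combine Theorem \ref{thm:petri} with a Lefschetz theorem, which computes the low-degree homology of the space of independent $(r+1)$-tuples of sections. We then remove basepoints by Segal's induction. Theorem \ref{thm:petri} supplies the transversality that Segal obtained from Riemann--Roch.

\subsection{Related work}
The classical dimension bounds for $W^r_d$ on an arbitrary curve are due to Martens, Mumford, Keem and Coppens \cite{Martens,Mumford,Keem,Coppens90}. They concern dimensions close to $d-2r$, which for $r\geq2$ and large $g-d$ is far above $\rho$. The case $k=2$ of Theorem \ref{thm:petri} is accessible to their method, the basepoint-free pencil trick, and Lemma \ref{lem:decomposable} is an argument of that kind. The main content of the theorem is the case $k\geq3$.

The use of ampleness to impose basepoints comes from Fulton--Harris--Lazarsfeld \cite{FHL}. Proposition \ref{prop:lefschetz} is a version with supports of the vanishing theorem of Fulton--Lazarsfeld \cite{FL81}; see also Debarre \cite{Debarre}.

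For a \emph{general} curve of given gonality, $\dim W^r_d$ was determined by Pflueger and Jensen--Ranganathan \cite{Pflueger,JR}. The finer geometry was worked out by Larson--Larson--Vogt \cite{LLV}, and Coppens \cite{Coppens26} studies the Petri map on such curves. Vogt \cite{Vogt} surveys this area. These results cover all $r$ and $d$, but they do not apply to a prescribed curve.

Kallel--Milgram \cite{KM} related the unstable homology of $\Mor_d(C,\P^r)$ to the loci $W^r_d(C)$. Segal's theorem was extended to varying curves by Ayala \cite{Ayala}, in Segal's range, and to higher-dimensional sources by Aumonier \cite{Aumonier}. The spaces of divisors in \S\ref{subsec:segal} are Segal's, and the inversion of the basepoint stratification in \S\ref{sec:hodge} is that of Kannan--Song.

\section{Line bundles and basepoints}\label{sec:lemmas}

In this section and the next, the characteristic is arbitrary. The empty set has codimension $\infty$. Noninjectivity of $V\otimes H^0(K-L)\to H^0(K)$ is a closed condition on $(L,V)\in G^{i-1}_d(C)$. Since these schemes are projective, $\Sigma^k_d$ is closed. It is empty for $k=1$, and the involution $L\mapsto K-L$ preserves ranks of relations. We omit the degree from $\Sigma^k_d$ when it is clear.

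\begin{lem}\label{lem:tangent}
Let $Z\subset\Pic^d(C)$ be an irreducible subvariety and let $L\in Z$ be general. Then $\rk\mu_L\leq\codim Z$. In particular, if $L\notin\Sigma^a$ and $h^0(L)\geq a$, then
\[ a\,h^1(L)\leq\codim Z, \]
and the same holds with $h^0$ and $h^1$ exchanged.
\end{lem}

\begin{proof}
On a smooth dense open subset of $Z$ the function $h^0$ is constant. There every section of $L$ extends to first order along $T_LZ\subset H^1(\calO_C)$. By Serre duality, this says that $T_LZ$ annihilates the image of $\mu_L$. For the second claim, $\mu_L$ is injective on $V\otimes H^0(K-L)$ for any $V\subset H^0(L)$ of dimension $a$.
\end{proof}

\subsection{Imposing basepoints}
Fix $p\in C$, and let $\mathcal P$ be the Poincar\'e bundle on $\Pic^d(C)\times C$ trivialized along $p$. Its restrictions $\mathcal P_x$ to $\Pic^d(C)\times\{x\}$ are numerically trivial. For a reduced divisor $D$ of large degree, let $E$ be the pushforward of $\mathcal P(D)$ to $\Pic^d(C)$, and let $e$ be its rank. The dual of $E$ is ample \cite[\S2]{FL81}. Hence $\Hom(E,F)$ is ample whenever $F$ is a direct sum of bundles $\mathcal P_x$.

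We use the following theorem of Fulton--Lazarsfeld \cite[Theorem II]{FL83}; see also \cite[Theorem 12.1]{Fulton}. Let $\mathcal H$ be an ample vector bundle on a projective variety. If $\mathcal C\subset\mathcal H$ is an irreducible closed cone of dimension $\rk\mathcal H$, then the intersection number of $\mathcal C$ with the zero section is positive. All sections define the same Gysin map, so every section of $\mathcal H$ meets $\mathcal C$.

\begin{lem}\label{lem:basepoints}
Let $B\subset G^{a-1}_d(C)$ be closed, and suppose that its image in $\Pic^d(C)$ contains an irreducible closed set $Z$ with $\dim Z\geq aj$. For every reduced effective divisor $X$ of degree $j$, the image of
\[ B_X:=\{(L,V)\in B\mid V\subset H^0(L-X)\} \]
in $\Pic^d(C)$ has dimension at least $\dim Z-aj$.
\end{lem}

\begin{proof}
Choose $D$ disjoint from $X$. Put $F=\bigoplus_{x\in X}\mathcal P_x$ and let $\sigma\colon E\to F$ be evaluation. Let $Z'\subset Z$ be irreducible and closed of dimension $aj$. Choose an irreducible closed $T\subset B$ which is generically finite onto $Z'$, and let $S\subset E_T$ be the tautological subbundle of rank $a$.

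The image of the total space of $\Hom(E_T/S,F_T)$ in $\Hom(E,F)$ is an irreducible closed cone. Its dimension is $aj+(e-a)j=ej$, the rank of $\Hom(E,F)$. It therefore meets $\sigma$, which means that $T$ meets $B_X$.

So the image of $B_X$ meets every $Z'$. A closed subset of $Z$ of dimension less than $\dim Z-aj$ would miss a general complete intersection of dimension $aj$ in $Z$.
\end{proof}

\subsection{Decomposable line bundles}
Call a line bundle $A$ \emph{decomposable} if $A=A_1+A_2$ with $h^0(A_1)\geq2$ and $h^0(A_2)\geq2$.

\begin{lem}\label{lem:decomposable}
If $b\leq2\gamma/3$, the decomposable line bundles have codimension at least $2\gamma/3-b$ in $\Pic^{g+b}(C)$.
\end{lem}

\begin{proof}
Let $Z\subset\Pic^s(C)$ be an irreducible family of globally generated line bundles of degree $s>0$, and let $P\in Z$ be general. The corresponding maps $f\colon C\to\P^1$ form a family of dimension at least $\dim Z+3$. The tangent space to the space of maps at $f$ is $H^0(2P)$, so
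\[ \dim Z\leq h^0(2P)-3. \]
If $2P$ is nonspecial, this gives $\dim Z\leq2s-g-2$. If $2P$ is special, then $\rk\mu_{2P}\geq h^0(2P)+h^1(2P)-1$, as one sees from vanishing orders at a point. Doubling is a finite map, so Lemma \ref{lem:tangent} and Riemann--Roch give
\[ \dim Z\leq2s+2-2h^0(2P)\leq2s-4-2\dim Z. \]
In either case,
\begin{equation}\label{eqn:pencils}
\dim Z\leq s-\min(s/3,\ g+2-s).
\end{equation}

A decomposable bundle of degree $g+b$ has the form $P_1+P_2+D$, where $D$ is effective and $P_i$ is globally generated of degree $s_i\geq\gamma$. Then $s_i\leq g+b-\gamma$, so for each $P_i$ the minimum in \eqref{eqn:pencils} is at least $\gamma/3$. The triples $(P_1,P_2,D)$ thus depend on at most $g+b-2\gamma/3$ parameters.
\end{proof}

\begin{lem}\label{lem:two}
Let $A$ be a line bundle which is not decomposable.
\begin{enumerate}
\item If $A$ has a nonzero section vanishing at $t$ general points, and doubly at $s$ of them, then $t+s<h^0(A)$.
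\item Let $v_1,\dots,v_k$ be rational sections of some line bundle, linearly independent over the ground field, and put
\[ R=\Bigl\{(w_1,\dots,w_k)\in H^0(A)^{\oplus k}\Bigm|\sum v_iw_i=0\Bigr\}. \]
If $R$ has a nonzero element vanishing at $t$ general points, then $2t<\dim R$.
\end{enumerate}
\end{lem}

\begin{proof}
Impose the points one at a time. A one-dimensional space of sections does not survive a general point. It is therefore enough to show that, on any subspace $U$ of dimension at least two, a general double point in (1), or a general point in (2), imposes at least two conditions.

Suppose this fails in (1). Then the ratio $f=w'/w$ of two independent elements of $U$ has $df=0$. So the characteristic $q$ is positive and $f=f_0^q$. The divisor of $w$ contains $q$ times the polar divisor of $f_0$, and $A$ is decomposable.

Suppose it fails in (2). Then two independent elements of $U$ satisfy $w'=fw$ for a nonconstant rational function $f$. Let $D$ be the divisor of common zeros of the coordinates $w_i$ of $w$. All the $fw_i$ are regular, so $f\in H^0(D)$ and $h^0(D)\geq2$. The $w_i$ span a space of dimension at least two, since otherwise $\sum v_iw_i=0$ would be a linear dependence among the $v_i$. Hence $h^0(A-D)\geq2$, and $A$ is decomposable.
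\end{proof}

\section{The linear bound}\label{sec:petri}

Put $c_k=\min_d\codim\Sigma^k_d$, so that $c_1=\infty$. The following recursion is the main step of the paper.

\begin{prop}\label{prop:recursion}
For $k\geq2$ we have $28k\,c_k\geq\min(c_{k-1},\gamma/3)$.
\end{prop}

\begin{proof}
Suppose not, and let $Z$ be a component of some $\Sigma^k_d$ of codimension $c=c_k$. Put
\[ a=k-1,\qquad\chi=d-g+1,\qquad j=28c,\qquad c'=c+aj. \]
Since $c'\leq28kc$, our assumption gives
\begin{equation}\label{eqn:assumption}
c'<c_{k-1}\qquad\text{and}\qquad3c'<\gamma.
\end{equation}
In particular $c'\leq g$. A general $L\in Z$ lies outside $\Sigma^a$, so it has a relation of rank exactly $k$. Hence $h^0(L)\geq k$ and $h^1(L)\geq k$. By Lemma \ref{lem:tangent}, both $a\,h^0(L)$ and $a\,h^1(L)$ are at most $c$. Therefore $c>0$ and
\begin{equation}\label{eqn:chi}
a|\chi|\leq c.
\end{equation}

\medskip\noindent\textbf{Imposing basepoints.}
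For a tuple $x=(x_1,\dots,x_j)$ of distinct points, write $X=\sum x_i$. Given $M\in\Pic^{d-j}(C)$, a \emph{witness} for $(M,x)$ consists of sections
\[ v_1,\dots,v_a\in H^0(M),\qquad v_k\in H^0(M+X),\qquad w_1,\dots,w_k\in H^0(K-M-X), \]
such that $v_1,\dots,v_k$ are linearly independent, the $w_i$ are not all zero, and $\sum v_iw_i=0$. We regard the $v_i$ as rational sections of $M$ and the $w_i$ as sections of $K-M$. Let $I$ be the constructible set of pairs $(M,x)$ having a witness.

Let $B\subset G^{a-1}_d(C)$ consist of the pairs $(L,V')$ such that $V'$ lies in a $k$-dimensional $V\subset H^0(L)$ for which $\mu_L$ is not injective on $V\otimes H^0(K-L)$. This set is closed, being the image of a closed subset of a projective scheme of flags. Its image in $\Pic^d(C)$ contains $Z$. A point $(L,V')\in B_X$ yields a witness for $(L-X,x)$. By Lemma \ref{lem:basepoints}, the fiber of $I$ over each $x$ has dimension at least $g-c'$.

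Hence $I$ contains an irreducible subvariety $I_0$ of dimension at least $g-c'+j$. Let $T$ be the closure of its image in $\Pic^{d-j}(C)$, and fix a general $M\in T$. Let $\Gamma\subset C^j$ be a component of the fiber of $I_0$ over $M$. Put $t=\dim\Gamma$ and $\delta=j-t\geq0$. Then
\begin{equation}\label{eqn:T}
\codim T\leq c'-\delta.
\end{equation}

\medskip\noindent\textbf{Bounding the invariants of $M$.}
By \eqref{eqn:assumption} and \eqref{eqn:T}, we have $M\notin\Sigma^a$. The bundle $A=K-M$ has degree $g+b$, where $b=j-\chi-1\leq c'$. Since $2\gamma/3-b>c'$, Lemma \ref{lem:decomposable} shows that $A$ is not decomposable.

By Riemann--Roch, $h^0(A)=j+u$ with $u=h^0(M)-\chi$. Since $h^0(M)\geq a$, Lemma \ref{lem:tangent} and \eqref{eqn:T} give $a(j+u)\leq c'-\delta$, that is,
\[ au+\delta\leq c. \]
Together with \eqref{eqn:chi}, this yields
\begin{equation}\label{eqn:small}
a\,h^0(M)+\delta\leq2c.
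\end{equation}
If $u\geq0$ then $u+\delta\leq c$, and if $u<0$ then $u+\delta\leq2c$. In both cases
\begin{equation}\label{eqn:h0A}
h^0(A)=t+u+\delta\leq t+2c.
\end{equation}

\medskip\noindent\textbf{Bounding the poles of $v_k$.}
Reorder the coordinates so that $(x_1,\dots,x_t)\colon\Gamma\to C^t$ is dominant. Take a general $x\in\Gamma$ and any witness for $(M,x)$. Let $\Pi\subset\{1,\dots,j\}$ index the points at which $v_k$ has a pole. We have $w_k\neq0$, because $M\notin\Sigma^a$. In the identity
\[ v_kw_k=-\sum_{i=1}^av_iw_i, \]
the right side vanishes on $X$. So $w_k\in H^0(A)$ vanishes at every $x_i$, and doubly when $i\in\Pi$. Lemma \ref{lem:two}(1) and \eqref{eqn:h0A} show that $\Pi$ has fewer than $2c$ elements in $\{1,\dots,t\}$. Since $\delta\leq2c$, we obtain
\[ |\Pi|\leq4c. \]

\medskip\noindent\textbf{Fixing the sections.}
Let $\Theta$ be the variety of data $(\Pi,(x_i)_{i\in\Pi},v_1,\dots,v_k)$, where $|\Pi|\leq4c$, the $v_i$ are linearly independent,
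\[ v_1,\dots,v_a\in H^0(M),\qquad\text{and}\qquad v_k\in H^0\Bigl(M+\sum_{i\in\Pi}x_i\Bigr). \]
By \eqref{eqn:small},
\[ \dim\Theta\leq4c+a\,h^0(M)+\bigl(h^0(M)+4c\bigr)\leq12c. \]
The pairs in $\Gamma\times\Theta$ which extend to a witness form a constructible set dominating $\Gamma$. Its fiber over some point of $\Theta$ therefore has dimension at least $t-12c$. Fix such a point, and hence the rational sections $v_1,\dots,v_k$.

Let $R$ be the space of relations among these sections, as in Lemma \ref{lem:two}(2). The chosen fiber dominates some coordinate projection $C^j\to C^{t-12c}$. So $R$ has a nonzero element vanishing at $t-12c$ general points. The map $R\to H^0(A)$ given by $w\mapsto w_k$ is injective, because $M\notin\Sigma^a$. Lemma \ref{lem:two}(2) and \eqref{eqn:h0A} now give
\[ 2(t-12c)<\dim R\leq h^0(A)\leq t+2c. \]
Thus $t<26c$. But $t=j-\delta\geq26c$ by \eqref{eqn:small}, a contradiction.
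\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:petri}]
Since $\lambda_k=28k\,\lambda_{k-1}$ and $\lambda_1\geq3$, Proposition \ref{prop:recursion} gives $c_k\geq\gamma/\lambda_k$ by induction on $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BN}]
The hypothesis implies $\rho\geq2$. So $W^r_d$ is nonempty and connected \cite[\S2]{FL81}, and each of its components has dimension at least $\rho$. By Theorem \ref{thm:petri}, $\dim\Sigma^{r+1}_d\leq\rho-2$. By Lemma \ref{lem:tangent},
\[ \dim(W^r_d\smallsetminus\Sigma^{r+1}_d)\leq\rho\qquad\text{and}\qquad\dim(W^{r+1}_d\smallsetminus\Sigma^{r+1}_d)\leq\rho-(r+1). \]
Thus $W^r_d$ is a determinantal scheme of the expected dimension, and hence Cohen--Macaulay. Outside $W^{r+1}_d\cup\Sigma^{r+1}_d$ the Petri map is injective, so $W^r_d$ is smooth there \cite[IV.4]{ACGH}. This subset has codimension at least two, so $W^r_d$ is normal by Serre's criterion. Being connected, it is irreducible.
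\end{proof}

\section{Frames and the Picard variety}\label{sec:frames}

From now on we work over $\C$. In this section $\gamma\geq\beta_rm$, and we put
\[ N=r+1,\qquad\ell=m+1,\qquad c=20N^2\ell,\qquad\Sigma_d=\Sigma_d^{2N}. \]
Then $c\leq\gamma/\lambda_{2N}\leq g$, and by Theorem \ref{thm:petri} each $\Sigma_d$ has codimension at least $c$. We continue to write $\chi=d-g+1$.

For a continuous map $f$, let $H_i(f)$ be the relative integral homology of its mapping cylinder. We call $f$ \emph{$\ell$-acyclic} if $H_i(f)=0$ for $i\leq\ell$. Such a map is an isomorphism on homology in degrees at most $m$. Compositions of $\ell$-acyclic maps are $\ell$-acyclic. If $f$ and $f'\circ f$ are $\ell$-acyclic, then so is $f'$.

Let $Y_d$ be the variety of tuples $(L,s_0,\dots,s_r)$, where $L\in\Pic^d(C)\smallsetminus\Sigma_d$ is trivialized at $p$ and the $s_i\in H^0(L)$ are linearly independent. It is a principal $\mathrm{GL}_N$-bundle over an open subset of $G^r_d(C)$ on which Petri's condition holds. It is therefore smooth of dimension $g+N\chi$.

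\begin{lem}\label{lem:shrink}
Suppose $\chi\geq-3\ell$. If $Z\subset\Pic^d(C)$ is closed of codimension at least $c-\ell-1$, then its preimage in $Y_d$ has codimension greater than $\ell$.
\end{lem}

\begin{proof}
Stratify $Z\smallsetminus\Sigma_d$ by irreducible subvarieties on which $h=h^0(L)$ and $h'=h^1(L)$ are constant. Consider a stratum with $h\geq N$, of codimension $z\geq c-\ell-1$. Its preimage has codimension $z-Nh'$, which exceeds $\ell$ if $h'<N$.

If $h'\geq N$, choose $N$-dimensional subspaces $V\subset H^0(L)$ and $W\subset H^0(K-L)$. The space $V\otimes H^0(K-L)+H^0(L)\otimes W$ consists of tensors of rank at most $2N$, so $\mu_L$ is injective on it. By Lemma \ref{lem:tangent},
\[ z\geq N(h+h'-N)=2Nh'+N\chi-N^2. \]
Hence $z-Nh'\geq(z-3N\ell-N^2)/2>\ell$.
\end{proof}

Deleting such a preimage from $Y_d$ will be called \emph{shrinking}. It does not change homology in degrees at most $2\ell$.

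\begin{prop}\label{prop:lefschetz}
If $\chi\geq-3\ell$, then $Y_d\to\Pic^d(C)$ is $\ell$-acyclic.
\end{prop}

\begin{proof}
All homology groups involved are finitely generated, so it suffices to use cohomology with coefficients in an arbitrary prime field $\F$. Put $J=\Pic^d(C)$ and $U=J\smallsetminus\Sigma_d$. Take $D$ and $E$ as in \S\ref{sec:lemmas}, with $f=\deg D$ large. Let $F$ be the pushforward of $\mathcal P(D)|_D$ and let $\sigma\colon E\to F$ be evaluation. Then $e-f=\chi$, and $G=G^r_d(C)$ is the locus in $\G=\mathrm{Gr}(N,E)$ of subspaces $S$ with $\sigma(S)=0$. Let $\pi\colon\G\smallsetminus G\to J$ be the projection, and put $\mathcal K=R\pi_*\F$.

Following \cite{FL81}, consider
\[ \mathcal A=\{\psi\in\Hom(F,E)\mid\operatorname{tr}(\sigma\psi)=1\},\qquad\widetilde{\mathcal A}=\{(S,\psi)\in\G\times_J\mathcal A\mid\operatorname{im}\psi\subset S\}. \]
The variety $\mathcal A$ is affine, since it is the complement of an ample divisor in the bundle of lines in $\Hom(F,E)$. The variety $\widetilde{\mathcal A}$ is an affine space bundle over $\G\smallsetminus G$, and $q\colon\widetilde{\mathcal A}\to\mathcal A$ is proper.

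For $1\leq i\leq N$, the locus in $\mathcal A$ where $\psi$ has rank $i$ has dimension at most $g+i(e+f-i)-1$. The fibers of $q$ over it have dimension $(N-i)(e-N)$. The first number plus twice the second is
\[ \dim\G+Nf-1+(N-i)(\chi-N+i)\ \leq\ \nu:=\dim\G+Nf-1+N\max(\chi,0). \]
Thus $Rq_*\F$ lies in perverse degrees at most $\nu$. Direct image under an affine morphism preserves this bound, by Artin's theorem \cite[4.1.1]{BBD}. Apply this to $\mathcal A\to J$ and to the map from $\mathcal A$ to a point. We find that $\mathcal K$ lies in perverse degrees at most $\nu$, and that $H^i(J,\mathcal K)=0$ for $i>\nu$.

Since $\dim\Sigma_d\leq g-c$, the first assertion gives $H^i(\Sigma_d,\mathcal K)=0$ for $i>\nu+g-c$. Therefore
\[ H^i_c(U,\mathcal K)=0\qquad\text{for }i>\nu+g-c+1. \]
By Verdier duality, $H^i(\G_U,G_U)=H^i(U,R\pi_!\F)$ is dual to $H_c^{2\dim\G-i}(U,\mathcal K)$. As $\dim\G-Nf=g+N(\chi-N)$, this group vanishes for
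\[ i<c-N\max(-\chi,0)-N^2, \]
and in particular for $i\leq\ell$.

Pulling back along the frame bundle of $S$, we see that the inclusion of $Y_d$ in the bundle of $N$-frames of $E|_U$ is $\ell$-acyclic. The fibers of the latter bundle over $U$ are $2(e-N)$-connected, and $U\to J$ is $(2c-1)$-connected. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:segal}}\label{subsec:segal}
We use the following consequence of the Thom isomorphism. Let $f$ be a holomorphic map of complex manifolds, transverse to a closed submanifold of codimension $q$ in its target. Let $f'$ and $f''$ be its restrictions over the submanifold and over the complement. Then there is an exact sequence
\begin{equation}\label{eqn:gysin}
H_{i+1-2q}(f')\to H_i(f'')\to H_i(f).
\end{equation}

\medskip\noindent\textbf{Based frames.}
Let $Y_d^*\subset Y_d$ be defined by $s_0(p)=\dots=s_r(p)=1$. We claim that $Y_d^*\to\Pic^d(C)$ is $\ell$-acyclic for $d\geq g-2\ell$.

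After shrinking $Y_d$ and $Y_{d-1}$, the zero scheme of the evaluation map $Y_d\to\C^N$ at $p$ is $Y_{d-1}$. This is smooth of codimension $N$, so $Y_d\to\Pic^d(C)\times\C^N$ is transverse to $\Pic^d(C)\times\{0\}$. By Proposition \ref{prop:lefschetz} and \eqref{eqn:gysin}, the map
\[ Y_d\smallsetminus Y_{d-1}\to\Pic^d(C)\times(\C^N\smallsetminus0) \]
is $\ell$-acyclic. By $\mathrm{GL}_N$-equivariance it is a map of fiber bundles over $\C^N\smallsetminus0$, which is simply connected. The relative Serre spectral sequence shows that the map on fibers is $\ell$-acyclic, as claimed. The same equivariance shows that Lemma \ref{lem:shrink} holds for $Y_d^*$.

\medskip\noindent\textbf{Spaces of divisors.}
Put $C^*=C\smallsetminus\{p\}$. Let $S_d$ be the complex manifold of tuples
\[ (D_0,\dots,D_r;\alpha_1,\dots,\alpha_r),\qquad D_i\in\Sym^dC^*,\quad\alpha_i\in H^1(\calO_C), \]
such that $\alpha_i$ maps to $\calO(D_i-D_0)$ under the universal covering $H^1(\calO_C)\to\Pic^0(C)$. It is a covering space of $(\Sym^dC^*)^N$. Up to homotopy, the Abel--Jacobi map $\Sym^dC^*\to\Pic^d(C)$ is the inclusion of the $d$-skeleton of a torus \cite{Ong}. Hence the map $S_d\to\Pic^d(C)$ given by $\calO(D_0)$ is $d$-connected.

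Taking divisors of sections gives an embedding
\[ f_d\colon Y_d^*\to S_d \]
onto an open subset of the analytic subspace $\{\alpha=0\}$. Since $Y_d^*$ is smooth of codimension $rg$, the map $\alpha$ is a submersion along it. For $d\geq g-2\ell$ we have $d>\ell$, so the previous step shows that $f_d$ is $\ell$-acyclic.

Let $S_d^\circ\subset S_d$ be the open set where the $D_i$ have no common point. The locus where their greatest common divisor has degree $e$ is a submanifold of codimension $re$, isomorphic to
\[ S^\circ_{d-e}\times\Sym^eC^*. \]
On it, $\alpha$ is pulled back from the first factor. Let $f_d^\circ$ be the restriction of $f_d$ over $S_d^\circ$. Its source is the space of maps in $\Mor_d^\circ(C,\P^r)$ sending $p$ to $[1:\dots:1]$.

\medskip\noindent\textbf{Removing basepoints.}
We prove by induction on $i$ that
\begin{equation}\label{eqn:induction}
H_i(f_d^\circ)=0\qquad\text{for }0\leq i\leq\ell\text{ and }d\geq g-2\ell+i.
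\end{equation}
Shrink $Y_d^*$ by deleting the preimage of
\begin{equation}\label{eqn:bad}
\bigcup_{e=0}^{\ell+1}\bigl(\Sigma_{d-e}+W^0_e\bigr),
\end{equation}
a closed set of codimension at least $c-\ell-1$. Now dividing a point of $Y_d^*$ by a common divisor of degree $e\leq\ell+1$ gives a point of $Y^*_{d-e}$, where $\alpha$ is a submersion. So $f_d$ is transverse to the strata with $e\leq\ell$. The strata with $e>\ell$ have codimension at least $r(\ell+1)$ in both source and target, and we delete them.

For $1\leq e\leq\ell$, the restriction of $f_d$ over the $e$th stratum is $f^\circ_{d-e}\times\mathrm{id}$, with a closed subset of its source removed. By Lemma \ref{lem:shrink}, applied for each divisor in $\Sym^eC^*$, this subset has codimension greater than $\ell$. By induction and the K\"unneth formula, the restriction has no relative homology in degrees at most $i-e$. Since $i+1-2re\leq i-e$, repeated use of \eqref{eqn:gysin} embeds $H_i(f_d^\circ)$ in $H_i(f_d)=0$. This proves \eqref{eqn:induction}. In particular, $f_d^\circ$ is $\ell$-acyclic for $d\geq g-\ell$.

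\medskip\noindent\textbf{Raising the degree.}
Choose a closed disc $\mathbb D$ around $p$, and distinct interior points $q_0,\dots,q_r$ different from $p$. Requiring the $D_i$ to avoid $\mathbb D$ does not change the homotopy type of $S_d$ or of its strata. On this open subset define a map $\tau_d$ to $S_{d+1}$ by adding $q_i$ to $D_i$. We add to $\alpha_i$ the lift of $\calO(q_i-q_0)$ given by a path in $\mathbb D\smallsetminus\{p\}$.

The map $\tau_d$ is $\ell$-acyclic for $d>\ell$, as one sees by projecting to the Picard variety. Letting the $q_i$ vary in small disjoint discs extends $\tau_d$ to an open embedding preserving the strata, so $\tau_d$ is transverse to them. Over the $e$th stratum it is $\tau^\circ_{d-e}\times\mathrm{id}$, up to homotopy equivalence. The induction just given shows that $\tau_d^\circ\colon S_d^\circ\to S_{d+1}^\circ$ is $\ell$-acyclic for $d\geq g-\ell$.

\medskip\noindent\textbf{Comparing with continuous maps.}
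Represent $\alpha_i$ by an antiholomorphic form. The corresponding line bundle is the trivial smooth bundle with the operator $\bar\partial+\alpha_i$. It has a unique meromorphic section $\phi_i$ with divisor $D_i-D_0$ and $\phi_i(p)=1$. Regarding $\phi_i$ as a function, we obtain a map to the based mapping space
\[ \Phi_d\colon S_d^\circ\to\Map_d^*(C,\P^r),\qquad(D;\alpha)\mapsto[1:\phi_1:\dots:\phi_r]. \]
The composition $\Phi_d\circ f_d^\circ$ is the natural inclusion.

The map $\tau_d$ multiplies $\phi_i$ by a fixed function $\psi_i$ with divisor $q_i-q_0$. The function $\phi_i$ has a unique logarithm on $\mathbb D$ vanishing at $p$. By our choice of lift, $\psi_i$ has a logarithm outside a smaller disc containing $p$ and the chosen paths. Using cutoff functions, we can deform the $\phi_i$ to be $1$ on an intermediate disc, and the $\psi_i$ to be $1$ outside it. Thus $\Phi_{d+1}\circ\tau_d^\circ$ is homotopic to $\Phi_d$ followed by the insertion of a fixed degree-one map on a disc around $p$. This insertion is a homotopy equivalence $\Map_d^*\to\Map_{d+1}^*$.

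For $d$ very large, $\Sigma_d$ is empty and degenerate maps have large codimension. Then $\Phi_d\circ f_d^\circ$ is $\ell$-acyclic by the based form of Segal's theorem \cite{Segal}, and hence so is $\Phi_d$. By descending induction, $\Phi_d$ is $\ell$-acyclic for all $d\geq g-\ell$, and hence so is $\Phi_d\circ f_d^\circ$.

Finally, evaluation at $p$ makes $\Mor_d^\circ(C,\P^r)$ and $\Map_d(C,\P^r)$ into fiber bundles over $\P^r$. The inclusion is $\ell$-acyclic on fibers, so it is $\ell$-acyclic. \qed

\section{Virtual Hodge numbers}\label{sec:hodge}

Let $\Q^\circ_{n,d}$ be the stack of genus-$g$ curves with $n$ not necessarily distinct markings, a line bundle $L\notin\Sigma^{2N}_d$ of degree $d$, and $N$ independent sections of $L$ up to a common scalar. It is smooth over $\M_g$, and its basepoint-free locus is $\M^\circ_{n,d}:=\M^\circ_{g,\ve^n}(\P^r,d)$. We suppress the symmetric groups from the notation.

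\begin{proof}[Proof of Corollary \ref{cor:hodge}]
Write $\equiv$ for equality in weights at least $2\Delta-m$. Stacks of dimension less than $\Delta-m$ do not contribute in these weights. Note that $\dim\Q^\circ_{n+k,d-k}=\Delta-rk$.

The curves of gonality at most $\gamma$ form a locus of dimension at most $2g+2\gamma-5$ in $\M_g$. Those of gonality less than $g/4$ therefore have codimension greater than $g/2>m$. All stacks in the statement are smooth over $\M_g$, so we may discard these curves. The results of \S\ref{sec:frames} then apply to every fiber.

Fix $0\leq k\leq m$ and a large integer $a$. Multiplication by the sections maps $\Q^\circ_{n+k,d-k}$ to the projective bundle over $\Pic^{d-k}_{g,\ve^{n+k}}$ with fibers
\[ \P\Hom\bigl(H^0(aK)^{\oplus N},H^0(L+aK)\bigr). \]
By Proposition \ref{prop:lefschetz}, this map is $\ell$-acyclic over each pointed curve. For a smooth morphism $\pi$, the stalks of $R\pi_!\pi^!\QQ$ compute the homology of the fibers. So the map of total spaces is an isomorphism on rational cohomology in degrees at most $m$. It is algebraic and $\bbS_{n+k}$-equivariant. Since $H^i_c$ has weights at most $i$, Poincar\'e duality gives
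\begin{equation}\label{eqn:Q}
\se(\Q^\circ_{n+k,d-k})\equiv\mathsf P_{n+k}\cdot\frac{\bbL^{N(d-k-g+1)}}{\bbL-1}.
\end{equation}

Next remove from $\Q^\circ_{n+k,d-k}$ the preimage of the set \eqref{eqn:bad}, taken in degree $d-k$, and stratify by the degree $i$ of the base divisor as in \cite[\S2]{KS}. The strata with $i>m$ have codimension greater than $m$. For $i\leq m$, the $i$th stratum is open in $\M^\circ_{n+k+i,d-k-i}/\bbS_i$. By Lemma \ref{lem:shrink}, its complement has codimension greater than $m$, and so does the removed preimage. Therefore
\begin{equation}\label{eqn:strata}
\se(\Q^\circ_{n+k,d-k})\equiv\sum_{i=0}^mh_i^\perp\,\se(\M^\circ_{n+k+i,d-k-i}).
\end{equation}

Apply $(-1)^ke_k^\perp$ to \eqref{eqn:strata} and sum over $0\leq k\leq m$. The terms with $0<k+i\leq m$ cancel, because $\sum_{k+i=s}(-1)^ke_kh_i=0$ for $s>0$. The terms with $k+i>m$ are negligible for reasons of dimension. Hence
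\[ \se(\M^\circ_{n,d})\equiv\sum_{k=0}^m(-1)^ke_k^\perp\,\se(\Q^\circ_{n+k,d-k}). \]
Substituting \eqref{eqn:Q} gives the stated formula, whose terms with $k>m$ are also negligible.
\end{proof}

\end{document}
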